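\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\hop}{\operatorname{hop}}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}

\title{Graph Connectivity in $p$ Passes and $n^{1+o(1)}/p$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
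We give a randomized algorithm that counts the connected components of an
$n$-vertex graph in $p$ passes over a read-only edge stream using
$n^{1+o(1)}/p$ bits, for every $1\le p\le n$. The edge order is
adversarial and the graph may be dense.

Henzinger, Raghavan, and Rajagopalan (1998) proved that $\Omega(n/p)$ bits
are necessary. Demetrescu, Finocchi, and Ribichini (SODA 2006) nearly
matched this bound by letting the algorithm write temporary streams, and
left the read-only model open. In that model, parallel random walks give
only about $n/\sqrt p$ bits, even on sparse graphs. We determine the
read-only tradeoff up to a factor $n^{o(1)}$.

We treat a pass as a permutation of the vertices, obtained by swapping the
endpoints of sampled edges as they arrive. The components become the orbits
of two permutations that can be evaluated only forwards. We then show how
to shrink the domain of such a pair by a large factor, at an evaluation
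cost that grows by almost the same factor. This step combines sparse
shortcuts with walks that choose their outgoing arcs without replacement.
\end{abstract}

\section{Introduction}\label{sec:intro}

Can extra passes over a graph make up for a memory that is too small to
hold its vertices? With $O(n\log n)$ bits, one pass is enough to maintain a
spanning forest and hence to decide connectivity. With much less memory,
an algorithm cannot even record which vertices it has visited.

The question goes back to the first work on graph streams. Henzinger,
Raghavan, and Rajagopalan~\cite{HRR98} showed that a $p$-pass algorithm
for connectivity needs $\Omega(n/p)$ bits. Demetrescu, Finocchi, and
Ribichini~\cite{DFR09} asked whether space can be traded for passes, and
observed that no natural graph problem was known to admit sublinear space
and sublinearly many passes in the read-only model. They obtained
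$O((n\log n)/p)$ bits for connectivity in the stronger W-Stream model,
where each pass writes the input of the next.

Writing helps because it lets the algorithm contract part of the graph and
continue with the contracted graph. A read-only algorithm has to recompute
every contraction each time it is used. The best read-only bound that we
know of avoids contraction altogether. It stores a set of random landmark
vertices and runs a random walk from each of them. On a path with $s$
landmarks, neighboring landmarks are about $n/s$ apart, so the walks need
about $(n/s)^2$ steps. This gives $s\approx n/\sqrt p$, which exceeds the
lower bound by a factor $\sqrt p$.

\subsection{Our result}

We write $[n]=\{1,\ldots,n\}$. Logarithms are to base two, and
$\widetilde O$ hides factors polylogarithmic in $n$.

\begin{theorem}[Main result]\label{thm:main}
There is a randomized polynomial-time algorithm that, given $n\ge4$,
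$p\ge1$, and a read-only stream of the edges of a simple graph
$G=([n],E)$, makes at most $p$ passes and outputs the number of connected
components of $G$ with probability at least $2/3$. It uses
\[
 \Bigl(1+\frac np\Bigr)\cdot
 2^{O\left((\log n)^{2/3}(\log\log n)^{1/3}\right)}
\]
bits of memory. For each fixed $0<\varepsilon\le1/2$, another setting of
its parameters uses
$O_\varepsilon\bigl((1+n/p^{1-\varepsilon})(\log n)^{O(1/\varepsilon)}\bigr)$
bits.
\end{theorem}

For example, $\sqrt n$ passes suffice with $n^{1/2+o(1)}$ bits, and
$n^{1+\varepsilon}$ passes suffice with polylogarithmic memory. Neither
bound depends on the number $m$ of edges. Table~\ref{tab:comparison} lists
the earlier bounds. Together with the lower bound of~\cite{HRR98}, the
theorem determines the exponent of the tradeoff for several problems.

\begin{corollary}\label{cor:tight}
For $1\le p\le n$, the randomized $p$-pass space complexity of each of the
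following problems is $n^{1+o(1)}/p$: connectivity, connectivity of two
given vertices, bipartiteness, and acyclicity. For fixed $\delta>0$, the
same space suffices for a $(1+\delta)$-approximation of the weight of a
minimum spanning forest with positive integer weights at most $n^{O(1)}$.
\end{corollary}

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
\toprule
Result & Model & Space for $p\le n$ passes (bits)\\
\midrule
Lower bound~\cite{HRR98} & Read-only & $\Omega(n/p)$\\
Spanning forest~\cite{FKMSZ05} & Read-only & $O(n\log n)$\\
Walks of~\cite{Kos13}, run in parallel & Read-only
  & $\widetilde O(n/\sqrt p+m/p)$\\
Contraction~\cite{DFR09} & W-Stream & $O((n\log n)/p)$\\
\midrule
Theorem~\ref{thm:main} & Read-only & $n^{1+o(1)}/p$\\
\bottomrule
\end{tabular}
\caption{Pass--space tradeoffs for undirected connectivity. The third row
concerns two given vertices. It is not stated in~\cite{Kos13}, but follows
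by advancing all the walks there by one step every $O(1)$ passes.}
\label{tab:comparison}
\end{table}

\paragraph{Computational model.}
The graph and the order of its edges are fixed before the algorithm draws
its random bits. Every pass presents the edges in that order. The space
bound counts everything the algorithm stores, including all random seeds.
The bounds on passes, space, and time hold on every execution. If the
order may change from pass to pass, we obtain the first bound of
Theorem~\ref{thm:main} with $(n+m)/p$ in place of $n/p$
(Proposition~\ref{prop:unordered}).

\paragraph{Main ideas.}
The algorithm does perform repeated contractions, but it never stores a
contracted graph until the last one. Each intermediate object is a pair of
permutations, evaluated by a procedure that calls the previous pair. The
aim is for a contraction by a factor $k$ to multiply the evaluation cost
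by only $k^{1+o(1)}$, where random walks would need $k^2$. We first add
shortcuts so that every point is a few hops from a landmark. An expensive
shortcut is attached only to a correspondingly rare point. We then send
walks through the resulting graph in such a way that the map from each
landmark to the next is again a permutation.

\subsection{Related work}

\paragraph{Connectivity in streams.}
The one-pass spanning forest algorithm~\cite{FKMSZ05} is optimal by a lower
bound of Sun and Woodruff~\cite{SW15}. Zhang~\cite{Zhang26} recently proved
an $\Omega(n\log n/p^2)$ bound for $p=o(\log n)$. With $o(n)$ space, one
pass yields additive estimates of the number of
components~\cite{HP19,PS18}, but not the exact count. Crouch, McGregor,
Valiant, and Woodruff~\cite{CMVW16} used random walks to trade space for
samples when the edges are drawn independently. Our reduction from graphs
to permutations uses the isolation of one cut edge by subsampling, as in
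Ahn, Guha, and McGregor~\cite{AGM12} and Kapron, King, and
Mountjoy~\cite{KKM13}. Reading an edge ordering as a product of
transpositions is classical; see D\'enes~\cite{Denes59}.

\paragraph{Small-space algorithms with random access.}
Landmarks were introduced for time--space tradeoffs by Broder, Karlin,
Raghavan, and Upfal~\cite{BKRU94}. Their bounds were improved by Barnes and
Feige~\cite{BF96}, Feige~\cite{Feige97}, and Kosowski~\cite{Kos13}.
Reingold's logarithmic-space algorithm~\cite{Reingold08} also builds a
sequence of implicit graphs, described by the rotation maps
of~\cite{RVW02}. Reingold, Trevisan, and Vadhan~\cite{RTV06} extended it to
regular directed graphs. Those constructions increase expansion and allow
an arbitrary polynomial overhead. Here the domain has to shrink, and the
total overhead has to be subpolynomial.

\paragraph{Shortcuts and vertex elimination.}
Our shortcuts combine skip lists~\cite{Pugh90} with the bunches of Thorup
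and Zwick~\cite{TZ05}. The hop bound adapts the analysis of their
emulators~\cite{TZ06,HuangPettie19} to a graph that keeps a bunch edge only
when both endpoints discover it. The analysis of the walks views random
pairing at a vertex as a noisy step of Gaussian elimination. This viewpoint
underlies the Laplacian solvers of Kyng and Sachdeva~\cite{KS16} and Cohen
et al.~\cite{CKKPPRS18}. We prove the versions of these tools that we need.

\section{Our approach and techniques}\label{sec:techniques}

The proof has four steps. We replace the stream by two permutations, add
shortcuts, route walks between landmarks, and iterate the last two steps.
In this overview, $k$ is the contraction factor of one iteration, and a
quantity is \emph{small} if it is at most $k^{o(1)}$.

\subsection{A pass as a permutation}

Put a token on every vertex. When a sampled edge arrives, exchange the
tokens on its endpoints. By the end of the pass the tokens have been
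permuted, and following any one of them takes $O(\log n)$ bits. If exactly
one sampled edge crosses a cut, then exactly one token leaves each side.
It follows that $O(\log^2n)$ such permutations have the components of $G$
as their orbits.

A token may cross many edges in one pass, and this is what removes the
dependence on $m$. The price is that we cannot invert the permutations,
since that would require reading the stream backwards.

\subsection{Shortcuts discovered from both ends}

Call two points adjacent if they lie on a common cycle of one of the
permutations. This relation is symmetric and can be explored using forward
evaluations alone. We sample a hierarchy of levels. A point explores its
surroundings until it meets a point of a higher level, and two points of
the same level are joined if each finds the other. Points on high levels
explore far, but there are few of them, so the average cost is small.

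Discovery must be mutual because the shortcut graph has to be regular, with
each arc known at both ends. A point on a long path can easily find a large
expander attached to that path, while a point inside the expander will not
find it in return. We show that mutual edges nevertheless lead from every
point to the top level in a small number of hops. The hops get shorter as
they approach their target.

\subsection{Walks that never reuse an arc}

Choose about a $1/k$ fraction of the points as landmarks. Independent walks
from the landmarks could collide, and then they would not define a
permutation. We instead give every point a random bijection from its
incoming arcs to its outgoing arcs. A walk then chooses its outgoing arcs
without replacement, and the map to the next landmark is a permutation.

Such a walk is not a Markov chain, so we do not analyze it step by step.
Given a cut of the landmarks, we fix one short path across the cut and
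reveal the bijections on that path last. An exact elimination of a point
cannot decrease the conductance across the cut. A random bijection differs
from exact elimination by a fluctuation of square-root size. If every arc
has enough parallel copies, some conductance survives, and so some walk
crosses the cut.

\subsection{The recursion}

One iteration divides the number of points by $k^{1-o(1)}$ and multiplies
the cost of an evaluation by $k^{1+o(1)}$. We stop when an evaluation costs
nearly $p$ passes. At that point $n^{1+o(1)}/p$ points remain, and we
evaluate the permutations at all of them in parallel. An orbit that loses
all of its points in some iteration was a short one, and we count it by
direct exploration.

\section{From a stream to two permutations}\label{sec:base}

A \emph{system} $\cS=(X,\alpha,\beta)$ is a finite set $X$ of \emph{points}
with two permutations $\alpha,\beta$ of $X$. Its \emph{orbits} are those of
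the group that $\alpha$ and $\beta$ generate. A \emph{call} to $\cS$
evaluates $\alpha$ or $\beta$ at one point. No algorithm below evaluates an
inverse.

We use the following form of Bor\r{u}vka's argument twice.

\begin{lemma}[Merging]\label{lem:merge}
Let $\cP$ be a partition of a finite set $V$. Let $\cP_0,\cP_1,\ldots$ be
random partitions that refine $\cP$, where $\cP_0$ consists of singletons
and $\cP_{r-1}$ refines $\cP_r$. Suppose that, conditional on the first
$r-1$ rounds, each block of $\cP_{r-1}$ that is not a block of $\cP$ is
strictly enlarged in round $r$ with probability at least $\gamma$. Then
$\Prb(\cP_R\ne\cP)\le|V|(1-\gamma/2)^R$.
\end{lemma}
\begin{proof}
Put $e_r=|\cP_r|-|\cP|$. At least $e_{r-1}$ blocks of $\cP_{r-1}$ are not
blocks of $\cP$. The number of blocks falls by at least half the number of
blocks that are enlarged. Hence $\E[e_r]\le(1-\gamma/2)\E[e_{r-1}]$, and
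Markov's inequality applies.
\end{proof}

\begin{lemma}[Base system]\label{lem:base}
The stream and a random seed of $O(\log^2n)$ bits determine a system on the
set $[n]\times\mathbb Z_{D_0}$, where $D_0=O(\log^2n)$, with the following
properties. Given the seed, a call takes at most one pass and $O(\log n)$
bits. With probability at least $1-n^{-3}$, the number of orbits equals the
number of components of $G$.
\end{lemma}
\begin{proof}
Let $\Lambda=\lceil2\log n\rceil+1$ and $R_0=\lceil32\log n\rceil$. For
each $r\in[R_0]$, independently choose a pairwise independent hash function
$g_r$ from vertex pairs to $\{0,1\}^\Lambda$. For $j\in[\Lambda]$, let
$E_{r,j}$ contain the edges $e$ for which $g_r(e)$ begins with $j$ zeros.
Let $\pi_{r,j}$ apply the transpositions $(u\ v)$, for $uv\in E_{r,j}$, in
stream order. We compute $\pi_{r,j}(v)$ in one pass by keeping the current
image of $v$. Each $\pi_{r,j}$ maps every component of $G$ to itself.

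Suppose that $k\ge1$ edges leave a vertex set $S$. Take
$j=\lceil\log(2k)\rceil\le\Lambda$ and put $x=k2^{-j}\in(1/4,1/2]$. By
pairwise independence, exactly one of the $k$ edges belongs to $E_{r,j}$
with probability at least $x-x^2\ge3/16$. In that event, every
transposition but one in $\pi_{r,j}$ preserves $S$, so
$\pi_{r,j}(S)\ne S$.

Let $\cP_r$ be the orbit partition of the permutations $\pi_{r',j}$ with
$r'\le r$. By Lemma~\ref{lem:merge} with $\gamma=3/16$, the partition
$\cP_{R_0}$ consists of the components of $G$, except with probability
$n(29/32)^{R_0}\le n^{-3}$. Finally, index the $D_0=\Lambda R_0$
permutations by $\mathbb Z_{D_0}$, and set $\alpha(v,i)=(\pi_i(v),i)$ and
$\beta(v,i)=(v,i+1)$. The orbits of this system are the sets
$P\times\mathbb Z_{D_0}$ with $P\in\cP_{R_0}$.
\end{proof}

\section{Shortcuts and their cost}\label{sec:shortcuts}

This section turns a system into a regular directed graph in which every
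point is close to a sparse random set. Throughout this section and the
next, $\cS=(X,\alpha,\beta)$ is a fixed system with
$X\subseteq\{0,1\}^b$, where $b=\lceil5\log n\rceil$.

\paragraph{Parameters.}
Let $I\ge42$ be an integer, let $F$ be a power of two, and put $K=F^{I+1}$.
We assume that $(I,F)$ is \emph{admissible}, meaning that
\begin{equation}\label{eq:admissible}
 F\ge10b\qquad\text{and}\qquad F\ge(22\log K)^I.
\end{equation}
The other parameters are powers of $F$:
\[
 D=F^3,\quad h=F^5,\quad M=F^{34},\quad N=DM,\quad t=F^{I+44},\quad
 Q=F^{I+41},\quad\theta=F^{41-I}.
\]
Section~\ref{sec:parameters} verifies the numerical inequalities among
them. Every hash function in these two sections is $t$-wise independent on
$\{0,1\}^b$, and different hash functions are independent. Each output bit
comes from a random polynomial of degree less than $t$ over
$\mathbb F_{2^b}$, and so takes $tb$ bits of seed.

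\subsection{Forward search and levels}

Let $\Gamma$ be the undirected graph on $X$ in which two points are
adjacent when they lie on a common cycle of $\alpha$ or of $\beta$. Its
components are the orbits of $\cS$. Write $d$ for distance in $\Gamma$. The
distance to a set that misses the orbit is infinite.

Breadth-first search in $\Gamma$ needs only forward calls. To process a
point, traverse its $\alpha$-cycle and then its $\beta$-cycle, skipping a
cycle that has already been traversed, and list each new point as it
appears. Every call is made at a point already listed, and no call is
repeated. Therefore $2q$ calls and $O(qb)$ bits suffice to list the first
$q$ points with their distances, or to exhaust an orbit with fewer than $q$
points.

Each $x\in X$ has three \emph{lists} of distinct points. One is the orbit
of $x$ in the order of this search from $x$. The other two are the cycles
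$\sigma(x),\sigma^2(x),\ldots,x$ for $\sigma\in\{\alpha,\beta\}$. The lists
depend only on $\cS$.

A hash function assigns to each point a string of $I$ uniform digits in
$[F]$. The \emph{level} $\lev(x)\in\{0,\ldots,I\}$ is the number of leading
digits equal to $1$. Define
\[
 A_i=\{x:\lev(x)\ge i\},\qquad w(x)=F^{\lev(x)}.
\]
Thus $\Prb(x\in A_i)=F^{-i}$. We call $w(x)$ the \emph{weight} of $x$.

\begin{lemma}[Regular levels]\label{lem:levels}
With probability at least $1-2^{-F/2}$, every list has both of the
following properties.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item For $0\le i\le I$, if the list has at least $F^{i+1}$ entries, then
one of its first $F^{i+1}$ entries lies in $A_i$.
\item For $0\le i<I$, at most $2F^2$ of its first $F^{i+2}$ entries lie in
$A_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each condition concerns at most $K\le t$ fixed points, whose levels are
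independent. Condition (R1) fails with probability at most
$(1-F^{-i})^{F^{i+1}}\le e^{-F}$. The count in (R2) has mean at most $F^2$,
so by the Chernoff bound it exceeds $2F^2$ with probability at most
$e^{-F^2/3}\le e^{-F}$. There are at most $3\cdot2^b(2I+1)$ conditions.
\end{proof}

From now on we fix levels that satisfy (R1) and (R2).

\subsection{The shortcut graph}

For $\sigma\in\{\alpha,\beta\}$ and $0\le j<I$, let $\sigma_j$ map each
$x\in A_j$ to the next point of $A_j$ on its $\sigma$-cycle, and let it fix
all other points. This is a permutation of $X$, and $\sigma_0=\sigma$.

For a point $x$ of level $i<I$, its \emph{bunch} is
\[
 B(x)=\{y\in A_i:\ d(x,y)<d(x,A_{i+1})\},
\]
ordered by the search from $x$. All members of $B(x)$ have level exactly
$i$. By (R1), the search from $x$ meets $A_{i+1}$ or exhausts the orbit
within $F^{i+2}$ points, and by then it has listed all of $B(x)$. So
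$|B(x)|\le2F^2$ by (R2). Points of level $I$ have empty bunches.

We give every point $D$ \emph{ports} and define a map $\rho$ from
$X\times[D]$ to itself.
\begin{itemize}
\item There is one \emph{skip port} $a$ for each of the $2I$ permutations
$\sigma_j$. On it, $\rho(x,a)=(\sigma_j(x),a)$.
\item There are $2F^2$ \emph{bunch ports}, numbered $1,\ldots,2F^2$. If $y$
is the $a$th member of $B(x)$ and $x$ is the $a'$th member of $B(y)$, then
$\rho(x,a)=(y,a')$.
\item In every remaining case, $\rho(x,a)=(x,a)$.
\end{itemize}
On the bunch ports $\rho$ is an involution, so $\rho$ is a bijection. Let
$\cH$ be the undirected graph on $X$ that joins $x$ and $y$ whenever $\rho$
maps a port of one to a port of the other. Its edges stay within orbits and
include the steps of $\alpha$ and $\beta$. Its components are therefore the
orbits of $\cS$.

\begin{lemma}[Cost of a port]\label{lem:cost}
The value $\rho(x,a)$ can be computed with at most $4F^2w(x)$ calls to
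$\cS$ and $O(bK)$ bits of workspace.
\end{lemma}
\begin{proof}
For $x\in A_j$, condition (R1) shows that $\sigma_j(x)$ is found within
$F^{j+1}\le Fw(x)$ calls. A bunch port needs the bunches of two points of
the same level $i<I$. Each takes at most $2F^{i+2}=2F^2w(x)$ calls and
lists at most $K$ points.
\end{proof}

\subsection{Few hops reach the top level}

The next lemma bounds distances in $\cH$. Its proof follows a shortest path
of $\Gamma$ in segments whose lengths decrease geometrically. Each segment
is short compared with its distance from the next level, which makes
discovery mutual.

\begin{lemma}[Hop bound]\label{lem:hops}
If an orbit meets $A_I$, each of its points is within distance $F^4$ of
$A_I$ in $\cH$. Every other orbit has diameter at most $F^4$ in $\cH$.
\end{lemma}
\begin{proof}
Let $\hop$ denote distance in the graph obtained from $\cH$ by identifying
all points of $A_I$. We first show that
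\begin{equation}\label{eq:adjacent}
 \hop(x,y)\le F^3\qquad\text{whenever }d(x,y)=1.
\end{equation}
Let $C$ be a cycle of $\sigma\in\{\alpha,\beta\}$, and let $j^*$ be the
largest level on $C$. Take $j<j^*$ and a point of $C\cap A_j$. By (R1), the
first $F^{j+2}$ entries of its $\sigma$-list include a point of $A_{j+1}$.
By (R2), at most $2F^2$ applications of $\sigma_j$ reach that point. Every
point of $C$ is thus within $2F^2j^*$ hops of $C\cap A_{j^*}$. If $j^*=I$,
the points of this set have been identified. If $j^*<I$, then
$|C|<F^{j^*+2}$ by (R1), so $C\cap A_{j^*}$ is a cycle of $\sigma_{j^*}$
with at most $2F^2$ points. In both cases any two points of $C$ are within
$4IF^2\le F^3$ hops, which proves~\eqref{eq:adjacent}.

Put $\Psi_i=F^3(22\log K)^i$. We prove by induction on $0\le i\le I$ that,
for $x,y$ in one orbit,
\begin{equation}\label{eq:induction}
 d(x,y)\le d(x,A_i)\quad\Longrightarrow\quad\hop(x,y)\le\Psi_i.
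\end{equation}
For $i=0$ the hypothesis forces $x=y$. Assume~\eqref{eq:induction} for some
$i<I$, and let $r_0=d(x,y)\le d(x,A_{i+1})$. The search from $x$ begins
with at least $r_0$ points at distance less than $r_0$, and none of them
lies in $A_{i+1}$. Hence $r_0<F^{i+2}\le K$ by (R1). Write a shortest path
as $x=z_{r_0},\ldots,z_1,z_0=y$. The triangle inequality gives
$d(z_r,A_{i+1})\ge r$ for every $r$.

Let $r\ge5$ and $\ell=\lfloor r/5\rfloor$. We claim that
$\hop(z_r,z_{r-\ell})\le2\Psi_i+1$. If one of these two points is at
distance at least $\ell$ from $A_i$, the claim follows
from~\eqref{eq:induction}. Otherwise let $u$ and $u'$ be points of $A_i$
nearest to $z_r$ and $z_{r-\ell}$, respectively. Then
\[
 d(u,u')<3\ell,\qquad d(u,A_{i+1})>r-\ell\ge4\ell,\qquad
 d(u',A_{i+1})>r-2\ell\ge3\ell.
\]
So $u$ and $u'$ both have level $i$, and each lies in the bunch of the
other. They are equal or adjacent in $\cH$. By~\eqref{eq:induction},
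$\hop(z_r,u)$ and $\hop(z_{r-\ell},u')$ are at most $\Psi_i$, and the claim
follows.

Since $r-\ell\le8r/9$, at most $6\log K$ such segments bring the index
below $5$. We cover the last four steps by~\eqref{eq:adjacent}. Thus
\[
 \hop(x,y)\le(6\log K)(2\Psi_i+1)+4F^3\le(22\log K)\Psi_i=\Psi_{i+1},
\]
which completes the induction.

By~\eqref{eq:admissible}, $\Psi_I\le F^4$. If the orbit of $x$ meets $A_I$,
apply~\eqref{eq:induction} with $i=I$ to a nearest point $y\in A_I$.
Otherwise~\eqref{eq:induction} applies to every $y$ in the orbit, and the
identification does not affect that orbit.
\end{proof}

\section{From short paths to a smaller system}\label{sec:routing}

We now choose landmarks and build permutations on their ports. We must show
that these permutations are cheap to evaluate and that they connect the
landmarks of each orbit.

\subsection{Landmarks and routings}

A second hash function assigns a uniform value $\eta(x)\in[F^I]$ to each
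point. The set of \emph{landmarks} is
\[
 Z=\{x\in X:\eta(x)\le w(x)\}.
\]
It contains $A_I$. The probability of being a landmark is proportional to
the cost in Lemma~\ref{lem:cost}, so a walk cannot spend much without
meeting one.

\begin{lemma}[Short paths across cuts]\label{lem:paths}
Let $O$ be an orbit and let $\varnothing\ne S\subsetneq O\cap Z$. Then
$\cH$ contains a path of length at most $h$ from $S$ to $Z\setminus S$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hops}, every point of $O$ is within distance $F^4$ of
$O\cap Z$ in $\cH$. Assign each point to a nearest landmark. Because $O$ is
connected, some edge has one end assigned to $S$ and the other assigned to
$Z\setminus S$. This gives a path of length at most $2F^4+1\le h$.
\end{proof}

Replace every port by $M$ copies, and let $\rho$ act on each copy
separately. It becomes a bijection of $X\times[N]$. If $\rho(x,a)=(y,a')$,
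we regard $(x,a)$ as an \emph{arc} with tail $x$ and head $y$. Every point
is the tail of $N$ arcs and the head of $N$ arcs. Every edge of $\cH$
carries at least $M$ parallel arcs in one of its two directions.

A \emph{routing} $\tau$ consists of a permutation $\tau_x$ of $[N]$ for
each point $x$. The \emph{successor} of an arc $(x,a)$ with
$\rho(x,a)=(y,a')$ is the arc $(y,\tau_y(a'))$. Taking successors permutes
the arcs. Let $\widehat\tau$ map each arc in $Z\times[N]$ to the first
later arc in $Z\times[N]$ on its cycle. This first-return map is a
permutation of $Z\times[N]$.

Call $\tau$ \emph{short} if the following holds for every sequence of
successive arcs with no tail in $Z$: the distinct tails in the sequence
have total weight less than $K$.

\begin{lemma}[Cost of a return]\label{lem:short}
A fixed routing is short with probability at least $1-2^{-F}$ over the
choice of $\eta$. If $\tau$ is short, then $\widehat\tau$ can be evaluated
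with at most $Q$ calls to $\cS$.
\end{lemma}
\begin{proof}
Start from any arc and record the distinct tails in order of appearance.
Take the shortest prefix of this record with total weight at least $K$, if
there is one. It is determined without $\eta$ and has at most $K\le t$
points. The probability that it contains no landmark is at most
\[
 \prod_x\bigl(1-w(x)F^{-I}\bigr)\le\exp(-KF^{-I})=e^{-F},
\]
where the product is over the prefix. A union bound over at most $2^bN$
starting arcs proves the first assertion.

To evaluate $\widehat\tau$, follow successors until the tail is a landmark.
The first tail has weight at most $F^I$. The arcs followed are distinct, so
each later tail occurs at most $N$ times. By Lemma~\ref{lem:cost}, the
number of calls is at most $4F^2(F^I+NK)\le Q$.
\end{proof}

\subsection{Crossing a cut}

For $Z\subseteq Y\subseteq X$, a \emph{$Y$-strand} is a sequence of
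successive arcs that starts at a point of $Y$ and stops on its first
arrival in $Y$. Each arc with tail in $Y$ begins exactly one $Y$-strand,
and each arc with head in $Y$ ends exactly one. The $Y$-strands depend only
on the permutations $\tau_x$ with $x\notin Y$.

Fix $Z$ and a set $S$ as in Lemma~\ref{lem:paths}. Fix also a shortest path
$v_0,\ldots,v_\ell$ in $\cH$ from $S$ to $Z\setminus S$. Then $\ell\le h$,
and no interior point of the path is a landmark. A strand is
\emph{relevant} if it visits a point of this path, possibly as one of its
ends. A \emph{crossing} is a relevant $Z$-strand with one end in $S$ and
the other in $Z\setminus S$.

\begin{lemma}[Crossing]\label{lem:crossing}
Fix $\tau_x$ arbitrarily for all $x\notin\{v_1,\ldots,v_{\ell-1}\}$, and
choose $\tau_{v_1},\ldots,\tau_{v_{\ell-1}}$ independently and uniformly.
With probability at least $7/8$ there is a crossing.
\end{lemma}
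\begin{proof}
For $Z\subseteq Y\subseteq Y_0:=Z\cup\{v_1,\ldots,v_{\ell-1}\}$, define
\[
 \cE(Y)=\min_f\sum_{x\to y}\bigl(f(x)-f(y)\bigr)^2 .
\]
The sum has one term for each relevant $Y$-strand, whose ends are denoted
by $x$ and $y$. The minimum is over functions $f:Y\to[0,1]$ that equal $0$
on $S$ and $1$ on $Z\setminus S$. Thus $\cE(Z)$ is the number of crossings.
The parallel arcs along the path are relevant $Y_0$-strands, so
Cauchy--Schwarz gives
\begin{equation}\label{eq:initial}
 \cE(Y_0)\ge M/\ell\ge M/h.
\end{equation}

We remove the interior points from $Y_0$ one at a time, revealing $\tau_v$
when $v$ is removed. Consider the step from $Y$ to $Y'=Y\setminus\{v\}$.
Let $k\le N$ be the number of $Y$-strands from $Y'$ to $v$. The number from
$v$ to $Y'$ is also $k$, and all of these strands are relevant. The
permutation $\tau_v$ continues each entering strand, possibly through some
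strands from $v$ to itself, into a leaving strand. The resulting bijection
between entering and leaving strands is uniform. Indeed, permuting the
arrival ports of the entering strands preserves the law of $\tau_v$ and
composes the bijection with that permutation. The $Y'$-strands are these
$k$ concatenations, which are relevant, together with the $Y$-strands that
have no end at $v$. If $k=0$, then $\cE(Y')=\cE(Y)$, so assume $k\ge1$.

Divide $Y'$ into \emph{classes}: the set $S$, the set $Z\setminus S$, and
one singleton for each remaining interior point. There are at most $h$
classes, and $f$ is constant on each. Let $k^-_\kappa$ count the entering
strands from class $\kappa$, and let $k^+_\lambda$ count the leaving
strands to class $\lambda$. The number $T_{\kappa\lambda}$ of
concatenations from $\kappa$ to $\lambda$ is hypergeometric. Its mean is
$\mu_{\kappa\lambda}=k^-_\kappa k^+_\lambda/k$, and its variance is at most
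its mean. Put
$\Delta_v=\sum_{\kappa,\lambda}|T_{\kappa\lambda}-\mu_{\kappa\lambda}|$.
Conditional on the earlier steps,
\begin{equation}\label{eq:fluctuation}
 \E[\Delta_v]\le\sum_{\kappa,\lambda}\sqrt{\mu_{\kappa\lambda}}
 \le h\sqrt k\le h\sqrt N.
\end{equation}

Let $f$ attain $\cE(Y')$, with value $f_\kappa$ on class $\kappa$. Extend
it to $Y$ by $f(v)=k^{-1}\sum_\lambda k^+_\lambda f_\lambda\in[0,1]$. This
choice makes the cross term vanish in the expansion
\[
 \sum_{\kappa,\lambda}\mu_{\kappa\lambda}(f_\kappa-f_\lambda)^2
 =\sum_\kappa k^-_\kappa\bigl(f_\kappa-f(v)\bigr)^2
 +\sum_\lambda k^+_\lambda\bigl(f(v)-f_\lambda\bigr)^2 .
\]
The right side is the contribution of all $Y$-strands with an end at $v$.
The contribution of the concatenations to $\cE(Y')$ is the left side with
$T_{\kappa\lambda}$ in place of $\mu_{\kappa\lambda}$. That replacement
changes it by at most $\Delta_v$. Therefore $\cE(Y')\ge\cE(Y)-\Delta_v$.

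By~\eqref{eq:fluctuation}, the total loss over all steps has expectation at
most $h^2\sqrt N\le M/(8h)$. With probability at least $7/8$ it is less
than $M/h$. In that event~\eqref{eq:initial} gives $\cE(Z)>0$.
\end{proof}

\subsection{Routings from a short seed}

We cannot store independent permutations for all points. A \emph{hashed
routing} uses one hash function to give each point $N$ keys of $F$ bits
each. The permutation $\tau_x$ ranks the keys of $x$, with ties broken by
index. An \emph{ideal routing} is defined in the same way from fully
independent keys. In an ideal routing, each $\tau_x$ is within total
variation distance $N^22^{-F}$ of uniform.

Let $q(Z)$ be the probability that an ideal routing is not short for the
landmark set $Z$. Averaging Lemma~\ref{lem:short} over ideal routings gives
\begin{equation}\label{eq:q}
 \E[q(Z)]\le2^{-F}.
\end{equation}

\begin{lemma}[Bounded independence suffices]\label{lem:hashed}
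Fix $Z$ with $q(Z)\le1/8$, and fix $S$ as in Lemma~\ref{lem:paths}. For a
hashed routing $\tau$, the permutation $\widehat\tau$ fails to preserve
$S\times[N]$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
Consider the following test, which is used only in this proof. At most
$2(h+1)N$ arcs have their head or tail on the fixed path. From each of
them, trace forwards and backwards until the $Z$-strand containing it is
known, or until its cycle closes without a landmark. Accept if a crossing
is found. Give up and reject as soon as the keys of more than $t$ points
would have to be read.

With $\rho$ and $Z$ fixed, this test is a decision tree of depth at most
$t$ in the keys. It therefore accepts hashed and ideal routings with the
same probability. On a short routing, each trace reads the keys of fewer
than $K$ points. Since $2(h+1)NK\le t$, the test then does not give up, and
it finds a crossing whenever one exists. By Lemma~\ref{lem:crossing}, it
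accepts an ideal routing with probability at least
\[
 7/8-hN^22^{-F}-q(Z)\ge1/2.
\]
A crossing in either direction shows that $\widehat\tau$ does not preserve
$S\times[N]$.
\end{proof}

\subsection{The contraction guarantee}

We collect the construction in the form needed for the recursion. Note that
$NF=F^{38}$.

\begin{proposition}[Contraction]\label{prop:contract}
Let $(I,F)$ be admissible, and let $\cS=(X,\alpha,\beta)$ be a system with
$X\subseteq\{0,1\}^b$. A random seed of $F^{O(I)}$ bits determines sets
$Z\subseteq X$ and $X'=Z\times[F^{38}]$ with $\E|X'|\le\theta|X|$. Whether
a point of $X$ lies in $Z$ depends only on that point and the seed. With
probability at least $1-2^{-F/4}$, the seed also determines a system
$\cS'=(X',\alpha',\beta')$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every orbit of $\cS$ that misses $Z$ has fewer than $K$ points.
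\item The orbits of $\cS'$ are the nonempty sets
$(O\cap Z)\times[F^{38}]$, where $O$ is an orbit of $\cS$.
\item A fixed procedure answers a call to $\cS'$ by making at most $Q$
calls to $\cS$, one at a time, using $F^{O(I)}$ additional space and time.
\end{enumerate}
\end{proposition}
\begin{proof}
The seed describes the level hash, the landmark hash, and $F$ independent
hashed routings $\tau^1,\ldots,\tau^F$. Its length is $F^{O(I)}$. A point
is a landmark with probability $\E[w(x)]F^{-I}\le(I+1)F^{-I}$, which gives
the bound on $\E|X'|$.

Suppose the levels satisfy (R1) and (R2). An orbit with at least $K$ points
meets $A_I\subseteq Z$ by (R1), so (i) holds. Identify $[F^{38}]$ with
$[N]\times[F]$ and set
\[
 \alpha'(z,a,r)=\bigl(\widehat{\tau^r}(z,a),\,r\bigr).
\]
Let $\beta'$ fix $z$ and move the label $(a,r)$ along one cycle of length
$NF$. If all $F$ routings are short, (iii) follows from
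Lemmas~\ref{lem:cost} and~\ref{lem:short}. Apart from the seed, the
procedure keeps only its current arc, the keys of one point, and the
workspace for one evaluation of $\rho$.

For (ii), fix $Z$ with $q(Z)\le1/8$. Let $\cP$ consist of the nonempty sets
$O\cap Z$. Let $\cP_r$ be the finest partition of $Z$ such that each of
$\widehat{\tau^1},\ldots,\widehat{\tau^r}$ preserves $S\times[N]$ for every
block $S$. Arcs stay within orbits, so $\cP_r$ refines $\cP$. The routing
$\tau^r$ is independent of $\cP_{r-1}$. Lemma~\ref{lem:hashed} therefore
allows us to apply Lemma~\ref{lem:merge} with $\gamma=1/2$, and
$\cP_F=\cP$ except with probability $2^b(3/4)^F$. The orbits of $\cS'$ are
the sets $S\times[F^{38}]$ with $S\in\cP_F$.

It remains to add the failure probabilities. The levels fail with
probability at most $2^{-F/2}$. By~\eqref{eq:q} and Markov's inequality,
$q(Z)>1/8$ has probability at most $8\cdot2^{-F}$. Some routing fails to be
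short with probability at most $F2^{-F}$. Together with the merging error,
these sum to at most $2^{-F/4}$.
\end{proof}

\section{Passes, space, and running time}\label{sec:passes}

Call a system $\cS_0$ on $X_0$ \emph{streamed} if three conditions hold.
Its points are strings of a common length at most $3\log n$. A call takes
at most one pass and $O(\log n)$ bits of workspace. During one pass, the
points of $X_0$ can be generated one after another, possibly with
repetitions, in $O(\log n)$ bits. For large $n$, the system of
Lemma~\ref{lem:base} is streamed once its seed is stored.

Suppose $Q^2\le p\le n^2$ and that we know a bound $n_0\ge|X_0|$. Put
\[
 J=\lfloor\log p/\log Q\rfloor-2,\qquad
 W=\lceil10(J+1)\,n_0\,\theta^J\rceil.
\]
Apply Proposition~\ref{prop:contract} $J$ times with independent seeds.
This gives systems $\cS_j$ on sets $X_j$, with landmarks $Z_j\subseteq X_j$
for $j<J$. Each application lengthens the points by $38\log F\le\log Q$
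bits. All points therefore have length at most $3\log n+\log p\le b$, as
the proposition requires. Algorithm~\ref{alg:count} counts the orbits of
$\cS_0$ using $W$ parallel workers.

\begin{algorithm}[t]
\caption{Counting the orbits of a streamed system}\label{alg:count}
\small
\begin{enumerate}[leftmargin=1.7em]
\item Draw and store the $J$ seeds. Set a counter to zero.
\item For $j=0,\ldots,J-1$, process $X_j$ in lexicographic order, in
batches of $W$ points. The worker for a point $x$ searches $\cS_j$ from $x$
until it has listed $K$ points or exhausted the orbit. It increments the
counter if the orbit is exhausted, misses $Z_j$, and has $x$ as its least
point.
\item Collect $X_J$, giving one worker to each point. Evaluate both
permutations of $\cS_J$ at every point and store the results.
\item Output the counter plus the number of orbits of the stored system.
\end{enumerate}
Output $0$ and stop if $|X_J|>W$, if more than $p$ passes would be needed,
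or if a procedure exceeds its bounds in
Proposition~\ref{prop:contract}(iii).
\end{algorithm}

\begin{proposition}[Counting orbits]\label{prop:count}
Let $(I,F)$ be admissible and let $Q^2\le p\le n^2$.
Algorithm~\ref{alg:count} makes at most $p$ passes and uses
\[
 \bigl(1+n_0\,p^{-1+82/I}\bigr)F^{O(I)}
\]
bits. With probability at least $0.89$, it outputs the number of orbits of
$\cS_0$.
\end{proposition}
\begin{proof}
We have $J+1\le F$. Conditioning on each application in turn, all $J$
contractions succeed except with probability $F2^{-F/4}\le0.01$. The sets
$X_j$ are determined by $X_0$ and the seeds whether or not the contractions
succeed, and $\E|X_j|\le n_0\theta^j$. By Markov's inequality, with
probability at least $0.9$,
\begin{equation}\label{eq:sizes}
 |X_j|\le10(J+1)n_0\theta^j\le W\theta^{j-J}\qquad(0\le j\le J).
\end{equation}
Assume both events. By (ii), the orbits of $\cS_j$ that meet $Z_j$
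correspond bijectively to the orbits of $\cS_{j+1}$. By (i), step~2 counts
each of the other orbits exactly once. The output is therefore correct,
provided that $p$ passes are enough.

By (iii), a call to $\cS_j$ makes at most $Q^j$ calls to $\cS_0$. We run
each worker until its next call to $\cS_0$ and then answer all pending
calls in one shared pass. Collecting a batch takes one more pass. In that
pass, for every generated point of $X_0$, we enumerate its extensions by
$j$ labels and test their membership in $X_j$ from the seeds. We retain the
$W$ least distinct unprocessed points and note whether any others remain.

A batch of $X_j$ thus takes at most $1+2KQ^j\le Q^{j+1}$ passes. The number
$\theta^{-1}$ is an integer and is at most $Q$. By~\eqref{eq:sizes}, there
are at most $\theta^{j-J}\le Q^{J-j}$ batches, so each value of $j$ costs
at most $Q^{J+1}$ passes. Step~3 costs at most $1+2Q^J\le Q^{J+1}$. The
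total is at most $(J+1)Q^{J+1}\le Q^{J+2}\le p$.

Each worker stores one search and a stack of at most $J+1$ procedure
frames. The total memory, including the seeds, is $WF^{O(I)}$. Finally,
$\theta=Q^{-(I-41)/(I+41)}$ and $Q^J>p/Q^3$, so
\[
 \theta^J\le Q^3p^{-(I-41)/(I+41)}\le Q^3p^{-1+82/I}.
\]
This gives the stated space bound. The stopping rule enforces the pass and
space bounds on every execution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $p\le n^2$, since both space bounds for a larger $p$
follow from those for $p=n^2$. Section~\ref{sec:parameters} gives two
choices of $(I,F)$ that are admissible for large $n$. If $n$ is below the
corresponding constant, or if $p<Q^2$, maintain a spanning forest in one
pass. For $p<Q^2$ its $O(n\log n)$ bits are at most $(n/p)F^{O(I)}$.

Otherwise apply Proposition~\ref{prop:count} to the system of
Lemma~\ref{lem:base}, with $n_0=nD_0$. The answer is correct with
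probability at least $0.89-n^{-3}>2/3$, and the space is
\begin{equation}\label{eq:space}
 \bigl(1+n\,p^{-1+82/I}\bigr)F^{O(I)}.
\end{equation}
The two parameter choices turn~\eqref{eq:space} into the two stated bounds.
In both cases $F^{O(I)}$ and the number of workers are polynomial in $n$.
A call to $\cS_j$ generates at most $(j+1)Q^j$ procedure calls, and a point
has at most $p$ extensions. The total running time is therefore polynomial.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
Running copies in parallel and taking the majority answer reduces the error
of a component count to any desired level. The graph is connected when the
count is one, and acyclic when the count is $n-m$. Two vertices are
connected exactly when adding a new vertex adjacent to both leaves the
count unchanged. The graph is bipartite exactly when its bipartite double
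cover has twice as many components. Each of these auxiliary graphs can be
generated from the stream.

For a minimum spanning forest, round the weights up to powers of
$1+\delta$. Let $c_i$ count the components formed by the edges of rounded
weight at most $(1+\delta)^i$, with $c_{-1}=n$. By Kruskal's algorithm, the
rounded optimum is $\sum_i(1+\delta)^i(c_{i-1}-c_i)$. Only $O(\log n)$
counts are needed, and they can share their passes.

For completeness we recall the lower bound~\cite{HRR98}. A $p$-pass
algorithm with $s$ bits gives a two-party protocol with $(2p-1)s$ bits of
communication. Deciding whether sets $A,B\subseteq[n-2]$ are disjoint needs
$\Omega(n)$ bits~\cite{KS92}. Add two vertices $u$ and $v$. Alice joins $u$
to $A$, and Bob joins $v$ to $B$. The sets intersect exactly when $u$ and
$v$ are connected. After the edge $uv$ is added, the graph is a forest if
the sets are disjoint and contains a triangle otherwise. If the players use
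the complements of their sets and add $uv$, the graph is connected exactly
when the sets are disjoint. In each case $s=\Omega(n/p)$.
\end{proof}

\subsection{Passes in different orders}

Only Lemma~\ref{lem:base} uses the assumption that all passes have the same
order. Without it, we can start from a larger system.

\begin{proposition}\label{prop:unordered}
Suppose that $m$ is given and that each pass may present the edges in a
different order. The number of components can be computed with probability
at least $2/3$ in $p$ passes and $(1+(n+m)/p)\,n^{o(1)}$ bits.
\end{proposition}
\begin{proof}
Let $X_0$ contain the ordered pairs $(u,v)$ with $u=v$ or $uv\in E$. Set
$\alpha(u,v)=(v,u)$ and $\beta(u,v)=(u,v^+)$. Here $v^+$ is the cyclic
successor of $v$ in the sorted list consisting of $u$ and its neighbors.
One pass finds $v^+$ in any edge order, so this system is streamed. Its
orbits correspond to the components of $G$. Repeat the proof of
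Theorem~\ref{thm:main} with $n_0=n+2m$.
\end{proof}

\section{Choice of parameters}\label{sec:parameters}

Table~\ref{tab:parameters} summarizes the parameters. We have not tried to
optimize their exponents, which affect only the constants hidden in
Theorem~\ref{thm:main}.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Role & Parameter & Value\\
\midrule
Search size & $K$ & $F^{I+1}$\\
Ports, copies, and arcs at a point & $(D,M,N)$ & $(F^3,F^{34},F^{37})$\\
Length of a path across a cut & $h$ & $F^5$\\
Independence of the hash functions & $t$ & $F^{I+44}$\\
Cost and size factors of a contraction & $(Q,\theta)$
  & $(F^{I+41},F^{41-I})$\\
\bottomrule
\end{tabular}
\caption{The parameters in terms of an admissible pair $(I,F)$.}
\label{tab:parameters}
\end{table}

\paragraph{Size constraints.}
Admissibility gives $F\ge22^I$ with $I\ge42$. In particular $F\ge6I+3$.
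Hence $2I+2F^2\le D$, so there are enough ports, and $4IF^2\le F^3$. The
remaining size estimates are
\begin{align*}
 h^3\sqrt N/M&=F^{-1/2}\le1/8, &
 2(h+1)NK&\le4F^{I+43}\le t,\\
 4F^2(F^I+NK)&\le8F^{I+40}\le Q, &
 (I+1)F^{38-I}&\le\theta.
\end{align*}

\paragraph{Probability constraints.}
We have $2^b\le2^{F/10}$ and $F^{80}\le2^{F/10}$. It follows that
\[
 3\cdot2^b(2I+1)e^{-F}\le2^{-F/2},\qquad 2^bNe^{-F}\le2^{-F},\qquad
 hN^22^{-F}\le1/4.
\]
Also $2^b(3/4)^F\le2^{-0.3F}$. The total error in
Proposition~\ref{prop:contract} is therefore at most
\[
 2^{-F/2}+(8+F)2^{-F}+2^{-0.3F}\le2^{-F/4}.
\]

\paragraph{The two space bounds.}
For the first bound, take $I=\lceil(\log n/\log\log n)^{1/3}\rceil$, and
let $F$ be the least power of two that is at least $(\log n)^I$. Then
$22\log K=O(I^2\log\log n)\le\log n$ for large $n$, so the pair is
admissible. Since $p\le n^2$, both $\log F^{O(I)}$ and $\log p^{82/I}$ are
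$O\bigl((\log n)^{2/3}(\log\log n)^{1/3}\bigr)$.

For the second bound, take $I=\lceil82/\varepsilon\rceil$, and let $F$ be
the least power of two that is at least $10b$. Here $I$ is constant and
$(22\log K)^I=o(F)$, so the pair is admissible for large $n$. We get
$p^{82/I}\le p^\varepsilon$ and $F^{O(I)}=(\log n)^{O(1/\varepsilon)}$.

\paragraph{The remaining gap.}
Each contraction loses a fixed power of $F$, and these losses multiply
across the recursion. We do not know whether $\widetilde O(n/p)$ bits
suffice for all $p\le n$, or whether a deterministic algorithm can achieve
the bound of Theorem~\ref{thm:main}.

\end{document}
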